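\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{conventions}[thm]{Conventions}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}

\title{Separated moduli spaces of Fano manifolds\\ that are not schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct deformation classes of Fano manifolds whose moduli stack, with no
member removed, is smooth, separated and Deligne--Mumford, but whose coarse
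moduli space is not a scheme. These spaces can contain complete non-projective
threefolds, and complete subvarieties of any dimension on which all line bundles
of the moduli space are numerically trivial.
\end{abstract}

\section{Introduction}

\subsection{Quasi-projectivity and Fano manifolds}

By the theorem of Keel and Mori \cite{KeM}, a separated moduli stack of finite
type with finite automorphism groups has a coarse moduli space, which is an
algebraic space. In the classical examples this space is quasi-projective. This
is due to Mumford \cite{GIT} for curves, and to Viehweg \cite{Vie} for
canonically polarized complex manifolds. Koll\'ar \cite{Kol} showed that it can
fail for rational manifolds with a suitably chosen polarization.

Fano manifolds carry a distinguished polarization, and their deformations are
unobstructed. Benoist \cite[\S 1.1]{Ben} raised the question of the generality in
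which their moduli spaces are quasi-projective. He proved that they are for many
multidegrees of complete intersections in $\PP^N$. Since then, K-stability has
given a positive answer for the manifolds that satisfy it: K\"ahler--Einstein Fano
manifolds have quasi-projective moduli \cite{LWX}, and the moduli spaces of
K-polystable Fano varieties are projective \cite{LXZ}.

In general some stability condition is needed merely to obtain a separated
space. The question that remains concerns the deformation classes which, like
Benoist's \cite{BenSep}, are separated as they stand. \emph{If the stack of all
Fano manifolds in a deformation class is separated, is its coarse moduli space
quasi-projective?} We show that the answer is no.

\subsection{Statement of the results}

We work over $\mathbb{C}$. Let $\mathcal{F}_n$ be the stack of all Fano manifolds
of dimension $n$.

\begin{thm}\label{main}
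Let $n=12$ or $n\geq 14$. There is a connected component of $\mathcal{F}_n$ which
is a smooth separated Deligne--Mumford stack, and whose coarse moduli space is
not a scheme.
\end{thm}

The examples belong to a series in which separatedness and quasi-projectivity can
be decided exactly. Fix integers
$$2\leq a<b<c,\qquad 1\leq l<c,$$
and consider in $\PP^a\times\PP^b\times\PP^c\times\PP^{a+c}$ the smooth complete
intersections of three hypersurfaces of multidegrees
$$D_1=(1,1,0,0),\qquad D_2=(0,1,1,0),\qquad D_3=(1,0,l,1).$$
They have dimension $n=2a+b+2c-3$ and anticanonical bundle
$\OO(a-1,b-1,c-l,a+c)$, so they are Fano. Put
$$\mu_i=\begin{cases}\max\big(l(a-2i),\,2b-c-2i\big)&\text{if }0\leq i\leq a,\\
2b-c-2i&\text{if }a<i\leq b,\end{cases}
\qquad\qquad \sigma=\sum_{i=0}^b\mu_i.$$

\begin{thm}\label{criterion}
\begin{enumerate}[(i)]
\item These complete intersections form a connected component $\MM$ of
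$\mathcal{F}_n$. It is smooth and irreducible.
\item The stack $\MM$ is separated if and only if $la>c$. It is then
Deligne--Mumford, with a separated coarse moduli space $M$.
\item Suppose that $la>c$. If $\sigma>0$, then $M$ is a quasi-projective scheme.
If $\sigma\leq 0$, then $M$ is not a scheme.
\end{enumerate}
\end{thm}

All three behaviours occur for $(a,b,c)=(3,4,5)$. The stack is not separated for
$l=1$, the coarse space is not a scheme for $l=2$, and it is quasi-projective for
$l=3,4$.

To deduce Theorem \ref{main}, take $a=2$ and $l=\lfloor c/2\rfloor+1$, so that
$c<2l\leq c+2$. If $b=3$ and $c\geq4$, then $n=2c+4$ and
$\sigma=2l+2-2c\leq 0$. If $b=4$ and $c\geq 5$, then $n=2c+5$ and
$\sigma\leq 9-2c<0$.

One might still hope for positivity along the complete subspaces of $M$. This
fails too.

\begin{thm}\label{complete}
\begin{enumerate}[(i)]
\item For every $r\geq1$, there are parameters with $la>c$ and a morphism
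$\PP^r\to\MM$ such that $\PP^r\to M$ is finite and $\Pic(\MM)\to\Pic(\PP^r)$ is
zero.
\item For $(a,b,c,l)=(2,5,6,5)$, Hironaka's smooth complete non-projective
threefold admits a morphism to $\MM$ that is finite over $M$. In particular, $M$
has a complete subspace that is not projective.
\end{enumerate}
\end{thm}

\subsection{The example of dimension 12}\label{twelve}

Take $(a,b,c,l)=(2,3,4,3)$. Granting Theorem \ref{criterion} (i) and (ii), one
explicit family shows that $M$ is not a scheme. Let $x,\xi,y,\zeta$ be the
coordinates on the four factors of $\PP^2\times\PP^3\times\PP^4\times\PP^6$. For
$(z_0,z_1)\neq(0,0)$, consider the equations
\begin{gather*}
\xi_0x_0+\xi_1x_1+(z_0^4\xi_2+z_1^2\xi_3)x_2=0,\\
\xi_0(z_0^2y_0+z_1^4y_1)+\xi_1y_2+\xi_2y_3+\xi_3y_4=0,\qquad
\sum_{i,j}\zeta_{i+j}x_iy_j^3=0.
\end{gather*}
They define a smooth variety, which is a tower of projective bundles over $\PP^2$
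(Lemma \ref{smooth}). They are invariant under the action of $\mathbb{G}_m$ with
weight $1$ on $z_0,z_1$ and with weights
$$(6,0,-6),\quad(-6,0,2,4),\quad(4,2,0,-2,-4),\quad(-18,-12,\dots,18)$$
on $x,\xi,y,\zeta$. The family therefore descends to $\PP^1$ and gives a morphism
$\gamma:\PP^1\to\MM$. The essential point is that each of the four lists has sum
zero.

\begin{prop}\label{curve}
Every line bundle on $\MM$ has trivial pullback by $\gamma$. The image $C$ of
$\PP^1$ in $M$ is a curve, and no point of $C$ has an open neighbourhood in $M$
that is a scheme.
\end{prop}

\begin{proof}
By Proposition \ref{component}, $\MM=[H/G]$. Here $H$ is open in the product of
the three projective spaces of equations, and $G$ is the product of four
projective linear groups. Let $\tilde G$ be the corresponding product of special
linear groups, and let $\hat H\to H$ be the $\mathbb{G}_m^3$-torsor of triples of
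equations.

A line bundle on $\MM$ gives a $\tilde G$-linearized line bundle on $H$. This is
the restriction of some $\OO(d_1,d_2,d_3)$, and its linearization is the natural
one by \cite[Proposition 1.4]{GIT}. Hence it is $\tilde G$-equivariantly trivial
on $\hat H$. Our family is a map $\mathbb{A}^2\setminus\{0\}\to\hat H$ which is
equivariant along a homomorphism $\mathbb{G}_m\to\tilde G$. This proves the first
assertion.

If $C$ were a point, $\gamma$ would be constant, because the stabilizers are
finite and $\PP^1$ is simply connected. But the $\PP^2$-bundle associated with the
first factor of $G$ is $\PP(\OO(6)\oplus\OO\oplus\OO(-6))$, which is not trivial.

Finally, suppose that an affine open $M_0\subset M$ meets $C$. Choose a function
on $M_0$ that vanishes at a point of $C\cap M_0$, but not on all of it. The closure
of its divisor in the smooth stack $\MM$ is a Cartier divisor whose pullback by
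$\gamma$ has positive degree. This contradicts the first assertion.
\end{proof}

\subsection{Plan of the paper}

Section \ref{geometry} describes the parameter space $H$. Its main result is that
our complete intersections admit no other Fano deformation or specialization,
which gives Theorem \ref{criterion} (i).

Section \ref{weights} proves an inequality on the weights of the equations under
a one-parameter subgroup. It leads to an explicit convex cone $\mathcal{D}$ of
weights. Quasi-projectivity requires $\mathcal{D}=\{0\}$, whereas separatedness
only requires that $\mathcal{D}$ contain no nonzero element invariant under
duality. The examples lie in the gap between these two conditions.

Section \ref{families} constructs the families of Theorem \ref{complete}.

\subsection{Relation to other work}

The closest earlier result is Koll\'ar's \cite{Kol}. His varieties are blow-ups
with an auxiliary polarization, and his locally versal examples are open subsets
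of a deformation class, chosen so that the group acts properly. Here neither a
polarization nor an open subset is chosen. The use of a non-stable point of a
proper action in \S\ref{git} follows \cite[\S1]{Kol}. The use of a numerically
trivial curve in \S\ref{twelve} goes back to Hironaka (see
\cite[Appendix B]{Har}).

As in \cite{Ben}, the Hilbert--Mumford criterion is checked by turning smoothness
into an inequality on weights. For $l=1$ our third equation is a nondegenerate
tensor of boundary format \cite[Chapter 14]{GKZ}, and the arithmetic progressions
of Lemma \ref{cone} appear in the study of such tensors by Ancona and Ottaviani
\cite{AO}. Wi\'sniewski's theorem \cite{Wis} has been used to control Fano
specializations before, for instance in \cite{WW}.

The manifolds at which $M$ fails to be a scheme have finite automorphism groups
and no K\"ahler--Einstein metric, since the K\"ahler--Einstein locus of $M$ is an
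open subscheme \cite{Oda,LWX}. Likewise, the families of Theorem
\ref{complete} (i) have maximal variation and trivial CM class, which cannot happen
with uniformly K-stable fibres \cite{CP}.

Our manifolds have Picard number $4$. We do not know whether examples exist with
Picard number $1$, or with $M$ complete.

\section{Geometry of the parameter space $H$}\label{geometry}

\begin{conventions}
The integers $2\leq a<b<c$ and $1\leq l<c$ are fixed. Let $A,V,W,E$ be vector
spaces of dimensions $a+1$, $b+1$, $c+1$, $a+c+1$, with bases numbered from $0$.
Projective spaces parametrize lines. We write
$$P=P_1\times P_2\times P_3\times P_4
=\PP(A)\times\PP(V^*)\times\PP(W)\times\PP(E^*),$$
with points $(x,\xi,y,\zeta)$. We use throughout that no two of $D_1,D_2,D_3$ are
comparable for the product order on $\mathbb{Z}^4$.
\end{conventions}

\subsection{Constructions}

\paragraph{The equations.}
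Equations of multidegrees $D_1,D_2,D_3$ have the form
$$F_1=\langle\xi,f(x)\rangle,\qquad F_2=\langle\xi,g(y)\rangle,\qquad
F_3=\langle\zeta,h(x,y)\rangle,$$
where $f:A\to V$ and $g:W\to V$ are linear, and $h:A\times W\to E$ has bidegree
$(1,l)$. We call $(f,g,h)$ \emph{nondegenerate} if $f$ is injective, $g$ is
surjective, and $h(x,y)\neq0$ whenever $x\neq0$ and $y\neq0$. An example is
\begin{equation}\label{standard}
\begin{gathered}
f^\circ(x)=(x_0,\dots,x_a,0,\dots,0),\qquad g^\circ(y)=(y_{c-b},\dots,y_c),\\
h^\circ(x,y)=\Big(\sum_{i+j=k}x_iy_j^l\Big)_{0\leq k\leq a+c}.
\end{gathered}
\end{equation}
Indeed, $h^\circ(x,y)$ lists the coefficients of
$(\sum x_iT^i)(\sum y_j^lT^j)$.

\begin{lemma}\label{smooth}
The scheme $X=\{F_1=F_2=F_3=0\}$ is smooth of codimension $3$ in $P$ if and only
if $(f,g,h)$ is nondegenerate. It is then a tower of three projective bundles over
$P_1$.
\end{lemma}

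\begin{proof}
If the triple is nondegenerate, then for each point of $P_1\times\dots\times P_j$
the equation $F_j$ defines a hyperplane in $P_{j+1}$. This gives the tower.
Otherwise, we find a point of $X$ at which the differential of one equation
vanishes.

If $f(x)=0$ with $x\neq 0$, choose $\xi\neq0$ vanishing on $f(A)$, which is
possible since $a<b$. Then $F_1$ vanishes to order two at $(x,\xi)$. Solve $F_2=0$
for $y$, and then $F_3=0$ for $\zeta$.

If $\xi\circ g=0$ with $\xi\neq 0$, choose $y\neq0$ in the kernel of $g$, which is
possible since $b<c$. Then $F_2$ vanishes to order two at $(\xi,y)$. Solve for $x$
and then for $\zeta$.

If $h(x,y)=0$ at a point of $P_1\times P_3$, the differential of $h$ there has
rank at most $a+c<\dim E$. Choose $\zeta\neq0$ vanishing on its image. Then $F_3$
vanishes to order two at $(x,y,\zeta)$. Solve $F_1=F_2=0$ for $\xi$.
\end{proof}

\paragraph{The group action.}
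Put
$$\bar H=\PP\Hom(A,V)\times\PP\Hom(W,V)\times\PP\Hom(A\otimes\Sym^lW,E),$$
and let $H\subset\bar H$ be the nonempty open set of nondegenerate triples. It is
stable under $G=PGL(A)\times PGL(V)\times PGL(W)\times PGL(E)$. The line bundles
$\OO(d_1,d_2,d_3)$ on $\bar H$ are linearized for the corresponding product
$\tilde G$ of special linear groups. The universal complete intersection over $H$
defines a morphism $[H/G]\to\mathcal{F}_n$.

\paragraph{Line bundles.}
The next lemma allows singularities.

\begin{lemma}\label{koszul}
Let $1\leq j\leq 4$, and let $Z\subset P_1\times\dots\times P_j$ be a complete
intersection of multidegrees $D_1,\dots,D_{j-1}$. For $k\in\mathbb{N}^j$, the sheaf
$\OO_Z(k)$ has no higher cohomology, and its sections are the forms of multidegree
$k$ modulo the equations. The number $h^0(Z,\OO_Z(k))$ does not depend on $Z$.
\end{lemma}

\begin{proof}
We have $D_1+D_2+D_3=(2,2,l+1,1)\leq(a,b,c,a+c)$. So every line bundle in the
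Koszul resolution of $\OO_Z(k)$ has degree at least $-\dim P_i$ on each factor
$P_i$, and has no higher cohomology.
\end{proof}

\begin{lemma}\label{nef}
Let $X$ be defined by a point of $H$. The hyperplane classes of the four factors
form a basis of $\Pic(X)$ and generate its nef cone.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{smooth}. For the second, it suffices
to find in $X$, for each $i$, a line in $P_i$ with the other coordinates constant.
For $i=1$ or $3$, take any such line in $P_1\times P_3$. It imposes at most $3\leq b$
linear conditions on $\xi$ and at most $l+1\leq a+c$ on $\zeta$, and these have
nonzero solutions. For $i=2$ or $4$, fix $(x,y)$. This imposes at most two
conditions on $\xi$ and one on $\zeta$, leaving at least a line in each factor.
\end{proof}

\subsection{Fano deformations}

The following proposition implies Theorem \ref{criterion} (i).

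\begin{prop}\label{component}
The morphism $[H/G]\to\mathcal{F}_n$ is an isomorphism onto a connected component.
\end{prop}

\begin{proof}
Let $\MM$ be the connected component containing the image. Let $X$ be defined by a
point of $H$, and let $Y$ be any Fano manifold in $\MM$.

\medskip
\noindent\emph{Step 1: $Y$ maps to $P$.}
The manifolds $X$ and $Y$ are linked by a chain of smooth families of Fano
manifolds over smooth connected curves. In such a family the groups
$\Pic=H^2(-,\mathbb{Z})$ form a local system, and the nef cone is locally constant
by Wi\'sniewski's theorem \cite[Theorem 1]{Wis}. By Lemma \ref{nef}, $\Pic(Y)$ has
a basis $L_1,\dots,L_4$ generating its nef cone. Invariance of Euler
characteristics and Kodaira vanishing give
\begin{equation}\label{hilbert}
h^0\Big(Y,\sum k_iL_i\Big)=h^0(X,\OO_X(k))\qquad\text{for all }k\in\mathbb{N}^4.
\end{equation}

For a nonempty $I\subset\{1,2,3,4\}$, let $Y\to Y_I$ be the contraction of the face
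of the Mori cone on which the $L_i$, $i\in I$, vanish \cite[Theorem 3.7]{KoM}. The
variety $Y_I$ is normal and projective. The $L_i$ with $i\in I$ descend to line
bundles on $Y_I$, their sum is ample, and their combinations have the same
sections as on $Y$.

By \eqref{hilbert} and Lemma \ref{koszul}, $(Y_{\{i\}},L_i)$ has the Hilbert
function of $(P_i,\OO(1))$. A projective variety of dimension $d$ with an ample
line bundle of degree $1$ having $d+1$ independent sections is $\PP^d$
\cite[Theorem 1.1]{KO}. We may therefore identify $Y_{\{i\}}$ with $P_i$.

\medskip
\noindent\emph{Step 2: $Y$ is a complete intersection in $P$.}
Write $Y_j=Y_{\{1,\dots,j\}}$, so that $Y_1=P_1$ and $Y_4=Y$. Let $X_j$ be the image
of $X$ in $P_1\times\dots\times P_j$. By \eqref{hilbert} and Lemma \ref{koszul},
$Y_j$ and $X_j$ have the same multigraded Hilbert function. Hence they have the
same dimension and the same intersection numbers. We show by induction that $Y_j$
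embeds in $P_1\times\dots\times P_j$ as a complete intersection of multidegrees
$D_1,\dots,D_{j-1}$.

Assume this for some $j\leq 3$. The morphism $\nu:Y_{j+1}\to Y_j\times P_{j+1}$ is
finite, since it pulls back an ample class to an ample class. The general fibre of
$Y_{j+1}\to Y_j$ has degree $1$ with respect to $L_{j+1}$, because the same is true
of $X_{j+1}\to X_j$. So $\nu$ is birational onto its image, which is a divisor.

By Lemma \ref{koszul},
$$h^0(Y_j\times P_{j+1},D_j)=h^0(X_{j+1},D_j)+1=h^0(Y_{j+1},D_j)+1.$$
Thus some form of multidegree $D_j$ vanishes on the image of $\nu$ and is nonzero
on the integral variety $Y_j\times P_{j+1}$. Its zero scheme $Z$ in this variety
is a complete intersection, so by Lemma \ref{koszul} it has the Hilbert function
of $Y_{j+1}$. The image of $\nu$ is then a component of $Z$ of the same degree as
$Z$. Hence $Z$ is irreducible and generically reduced. It is Cohen--Macaulay, so
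it is reduced. The inclusion $\OO_Z\subset\nu_*\OO_{Y_{j+1}}$ is an equality,
because both sheaves have the same Hilbert polynomial. Therefore $Y_{j+1}\simeq Z$.

\medskip
\noindent\emph{Step 3: families.}
Let $\mathcal{Y}\to B$ be a family in $\MM$. The classes $L_1,\dots,L_4$ on a fibre
are intrinsic: they are the primitive generators of the nef cone, ordered by their
numbers of sections $a+1<b+1<c+1<a+c+1$. Since $H^1(\OO)=H^2(\OO)=0$ on the
fibres, they extend \'etale locally on $B$ to line bundles on $\mathcal{Y}$, unique
up to line bundles from the base. By Lemma \ref{koszul}, the direct images of their
nonnegative combinations are locally free and commute with base change.

The projective frames of the direct images of the four $L_i$ form a $G$-torsor
$T\to B$. By Step 2, the natural map $\mathcal{Y}_T\to P\times T$ is a closed
immersion. By Lemma \ref{koszul}, the forms of multidegree $D_j$ vanishing on
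$\mathcal{Y}_T$ make up a line subbundle of the trivial bundle of all such forms.
These three line bundles define an equivariant morphism $T\to H$, and
$\mathcal{Y}_T$ is the pullback of the universal complete intersection. This
construction is a quasi-inverse to $[H/G]\to\MM$.
\end{proof}

\section{Bounding the weights}\label{weights}

\begin{conventions}
A \emph{weight system} $\lambda=(\alpha,v,w,e)$ consists of four non-increasing
real sequences indexed by the bases of $A,V,W,E$. It is \emph{normalized} if each
sequence has sum zero. Its \emph{dual} $\lambda^*$ is obtained by changing all signs
and reversing each sequence. An integral weight system defines a one-parameter
subgroup $\lambda(t)$, which multiplies the $i$-th basis vector of $A$ by
$t^{\alpha_i}$, and similarly for $V,W,E$.

The coefficient of $x_i$ in the component $f_k$ has weight $v_k-\alpha_i$. That of
$y_j$ in $g_k$ has weight $v_k-w_j$. That of $x_iy_{j_1}\cdots y_{j_l}$ in $h_k$ has
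weight $e_k-\alpha_i-w_{j_1}-\dots-w_{j_l}$. We write $\wt_\lambda(f)$,
$\wt_\lambda(g)$, $\wt_\lambda(h)$ for the smallest weight of a nonzero coefficient.
\end{conventions}

\subsection{Weights of a nondegenerate triple}

Define three concave, positively homogeneous functions of $\lambda$ by
\begin{gather*}
\theta_1=\min_{0\leq i\leq a}(v_i-\alpha_i),\qquad
\theta_2=\min_{0\leq i\leq b}(v_i-w_{i+c-b}),\\
\theta_3=\min_{0\leq i\leq a,\ 0\leq j\leq c}(e_{i+j}-\alpha_i-lw_j).
\end{gather*}

\begin{prop}\label{ineq}
If $(f,g,h)$ is nondegenerate, then
$$\wt_\lambda(f)\leq\theta_1(\lambda),\qquad\wt_\lambda(g)\leq\theta_2(\lambda),
\qquad\wt_\lambda(h)\leq\theta_3(\lambda).$$
All three are equalities for the triple \eqref{standard}.
\end{prop}

\begin{proof}
The map $f$ cannot send the span of the first $i+1$ basis vectors of $A$ into the
span of the first $i$ basis vectors of $V$. So some $f_k$ with $k\geq i$ involves
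one of $x_0,\dots,x_i$, and $\wt_\lambda(f)\leq v_i-\alpha_i$.

The $b-i+1$ linear forms $g_i,\dots,g_b$ are independent. They cannot involve only
the $b-i$ variables $y_j$ with $j>i+c-b$. Hence
$\wt_\lambda(g)\leq v_i-w_{i+c-b}$.

Consider the subvariety $\PP^i\times\PP^j$ of $P_1\times P_3$ with coordinates
$x_0,\dots,x_i$ and $y_0,\dots,y_j$. The $i+j$ sections $h_0,\dots,h_{i+j-1}$ of the
ample bundle $\OO(1,l)$ have a common zero on it. Some $h_k$ with $k\geq i+j$ is
nonzero at this point, and so contains a monomial in these coordinates alone.
Hence $\wt_\lambda(h)\leq e_{i+j}-\alpha_i-lw_j$.

The last assertion is immediate from \eqref{standard}.
\end{proof}

Let $\mathcal{D}$ be the convex cone of normalized weight systems on which
$\theta_1,\theta_2,\theta_3$ are all nonnegative.

\begin{lemma}\label{cone}
A normalized weight system belongs to $\mathcal{D}$ if and only if there is a real
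number $\rho\geq0$ such that, for all indices,
$$\alpha_i=\rho\, l(a-2i),\quad w_j=\rho(c-2j),\quad e_k=\rho\, l(a+c-2k),\quad
v_i\geq\rho\mu_i.$$
Consequently:
\begin{enumerate}[(i)]
\item If $la>c$, the only $\lambda\in\mathcal{D}$ with $\lambda=\lambda^*$ is $0$.
\item If $\sigma>0$, then $\mathcal{D}=\{0\}$. If $\sigma\leq0$, then $\mathcal{D}$
contains a nonzero integral weight system.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose uniformly at random a lattice path from $(0,0)$ to $(a,c)$ with steps
$(1,0)$ and $(0,1)$. Let $p_{ij}>0$ be the probability that it visits $(i,j)$.
Every path meets each antidiagonal once, so $\sum_{i+j=k}p_{ij}=1$. Counting the
visits to each column identifies the paths with the $(a+1)$-tuples of positive
integers of sum $a+c+1$. By symmetry, $\sum_jp_{ij}$ is independent of $i$.
Similarly $\sum_ip_{ij}$ is independent of $j$. For normalized $\lambda$ we obtain
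$$\sum_{i,j}p_{ij}\,(e_{i+j}-\alpha_i-lw_j)=0.$$

It follows that $\theta_3\geq0$ if and only if $e_{i+j}=\alpha_i+lw_j$ for all
$i,j$. In that case $\alpha_i-\alpha_{i+1}=l(w_j-w_{j+1})$ for all $i<a$ and $j<c$.
Calling this common value $2\rho l$ gives the formulas for $\alpha,w,e$.
Conversely, these formulas imply $\theta_3=0$. Given them, the conditions
$\theta_1\geq0$ and $\theta_2\geq0$ say exactly that $v_i\geq\rho\mu_i$ for all $i$.

Note that $\rho=0$ forces $\lambda=0$, since $v$ has sum zero. If
$\lambda=\lambda^*$, then
$$\rho\, la\leq\rho\mu_0\leq v_0=-v_b\leq-\rho\mu_b=\rho c,$$
which proves (i). Summing the inequalities on $v$ gives $0\geq\rho\sigma$, which
proves the first half of (ii). If $\sigma\leq0$, take $\rho=1$,
$v_0=\mu_0-\sigma$, and $v_i=\mu_i$ for $i>0$. This sequence is non-increasing
because $(\mu_i)$ is.
\end{proof}

\subsection{Separatedness}

\begin{proof}[Proof of Theorem \ref{criterion} (ii)]
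Suppose that $la>c$. We check the valuative criterion of properness for
$G\times H\to H\times H$. Let $R=\mathbb{C}[[t]]$, and suppose that
$\tau\in G(\mathbb{C}((t)))$ carries one point of $H(R)$ to another. We must show
that $\tau\in G(R)$. By the theory of elementary divisors, we may change both
points by elements of $G(R)$ and assume that $\tau=\lambda(t)$ for an integral
weight system $\lambda$.

Represent the two points by triples $(f,g,h)$ and $(f',g',h')$ over $R$ with
nondegenerate reductions. Then $f'=t^{-\kappa}\lambda(t)\cdot f$ up to a unit, for
some $\kappa\in\mathbb{Z}$. Every coefficient of $f$ that is a unit must have weight
at least $\kappa$. Proposition \ref{ineq}, applied to the reduction, gives
$\theta_1(\lambda)\geq\kappa$. Exchanging the two points and reversing the bases
gives $\theta_1(\lambda^*)\geq-\kappa$. Hence
$$\theta_1(\lambda+\lambda^*)\geq\theta_1(\lambda)+\theta_1(\lambda^*)\geq0.$$
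The same argument applies to $\theta_2$ and $\theta_3$.

The weight system $\lambda+\lambda^*$ is normalized and self-dual, so it is zero by
Lemma \ref{cone} (i). This means that each of the four sequences of $\lambda$ is
constant, so that $\lambda(t)$ is the identity of $G$. Thus $\MM$ is separated. Its
stabilizers are proper and affine, hence finite. So $\MM$ is Deligne--Mumford, and
it has a separated coarse moduli space by \cite{KeM}.

Suppose now that $la\leq c$. Choose $\varepsilon\in\{0,1\}$ with
$la+\varepsilon\equiv c\pmod 2$, and put
$$\alpha_i=l(a-2i)+\varepsilon,\qquad w_j=c-2j,\qquad e_k=l(a+c-2k)+\varepsilon.$$
The $\alpha_i$ are distinct members of the set of the $w_j$. Choose a subset
$\{v_0>\dots>v_b\}$ of this set that contains all the $\alpha_i$. Let $f$ and $g$ be
the coordinate inclusion and the coordinate projection that preserve weights. Then
$(f,g,h^\circ)$ is a point of $H$ fixed by $\lambda$. Its stabilizer is not proper,
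so $\MM$ is not separated.
\end{proof}

\subsection{Geometric invariant theory}\label{git}

\begin{proof}[Proof of Theorem \ref{criterion} (iii)]
Suppose that $\sigma>0$. Let $\Sigma$ be the compact convex set of normalized
weight systems with $\alpha_0+v_0+w_0+e_0=1$. By concavity of the $\theta_i$, the set
$$\{u\in\mathbb{R}^3:\text{ there is }\lambda\in\Sigma\text{ with }
u_i\leq\theta_i(\lambda)\text{ for }i=1,2,3\}$$
is closed and convex. It does not contain $0$, by Lemma \ref{cone} (ii). A
separating hyperplane gives real numbers $d_i\geq0$ such that
$\sum d_i\theta_i<0$ on $\Sigma$. As $\Sigma$ is compact, we can perturb and rescale
the $d_i$ to make them positive integers.

Every nontrivial one-parameter subgroup of $\tilde G$ is conjugate to one defined
by a nonzero normalized weight system $\lambda$. By Proposition \ref{ineq}, every
point of $H$ satisfies
$$d_1\wt_\lambda(f)+d_2\wt_\lambda(g)+d_3\wt_\lambda(h)<0.$$
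By the Hilbert--Mumford criterion \cite[Theorem 2.1]{GIT}, $H$ lies in the stable
locus of $\bar H$ for the ample bundle $\OO(d_1,d_2,d_3)$. Therefore $M$ is open in
the projective GIT quotient.

Suppose now that $\sigma\leq0$. We show that the point of $M$ defined by
$(f^\circ,g^\circ,h^\circ)$ has no affine open neighbourhood $M_0$. Assume that it
has one, and let $H_0\subset H$ be its preimage. The morphism $H\to M$ is affine:
indeed $H\to\MM$ is a $G$-torsor, and \'etale locally on $M$ the stack $\MM$ is the
quotient of an affine scheme by a finite group. So $H_0$ is affine.

The complement of $H_0$ in $\bar H$ is therefore a $G$-stable divisor. Its equation
$\Phi(f,g,h)$ is invariant under $\tilde G$, which has no nontrivial characters. It
has positive degree in each of $f,g,h$, since $H_0$ contains no complete curve.

By Lemma \ref{cone} (ii), there is a nonzero integral $\lambda\in\mathcal{D}$. By
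the equality case of Proposition \ref{ineq}, the triple
$\lambda(t)\cdot(f^\circ,g^\circ,h^\circ)$ has a limit in the vector space of
triples as $t\to0$. The invariant $\Phi$ does not vanish at this limit. So its
three entries are nonzero, and it defines a point of $H_0$. This point is fixed by
$\lambda$, which contradicts the finiteness of the stabilizers on $H$.
\end{proof}

\section{Complete families}\label{families}

Throughout this section $la>c$. Let $Y$ be a complete variety with vector bundles
$\cA,\cV,\cW,\cE$ of ranks $a+1$, $b+1$, $c+1$, $a+c+1$. Maps
$$f:\cA\to\cV,\qquad g:\cW\to\cV,\qquad h:\cA\otimes\Sym^l\cW\to\cE$$
that are nondegenerate at every point define a morphism $Y\to[H/G]=\MM$.

\begin{lemma}\label{contracted}
If $Y\to M$ contracts an irreducible curve, then the pullback of $\cW$ to its
normalization is semistable, and the pullback of $\ker g$ has the same slope.
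\end{lemma}

\begin{proof}
The map from the normalization to $\MM$ factors through the classifying stack of a
finite group, so it becomes constant on a finite cover. There $\cW$ is a trivial
bundle tensored with a line bundle, and $\ker g$ comes from a constant subspace.
\end{proof}

For any line bundle $L$ on $Y$, the formula for $h^\circ$ in \eqref{standard}
defines a suitable map $h$ for the bundles
\begin{equation}\label{bundles}
\cA=\bigoplus_{i=0}^aL^{l(a-2i)},\qquad\cW=\bigoplus_{j=0}^cL^{c-2j},\qquad
\cE=\bigoplus_{k=0}^{a+c}L^{l(a+c-2k)}.
\end{equation}
This remains true after tensoring $\cA$ and $\cE$ with the same line bundle. It
therefore suffices to find a quotient $\cV$ of $\cW$ that contains a twist of $\cA$
as a subbundle.

\subsection{Families on which all line bundles are trivial}

\begin{proof}[Proof of Theorem \ref{complete} (i)]
Let $q$ be a large integer, and put
$$a=2,\qquad b=2r+3,\qquad l=(r+1)q,\qquad c=l+1.$$
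Then $a<b<c$ and $l<c<la$. On $\PP^r$, with coordinates $z_0,\dots,z_r$, use
\eqref{bundles} with $L=\OO(1)$. Thus $\cA=\OO(2l)\oplus\OO\oplus\OO(-2l)$. Set
$$\cV=\OO(2l)\oplus\OO\oplus\OO(-q)^{\oplus(2r+2)}.$$
Let $f$ be the identity on the first two summands, and let it send $\OO(-2l)$ to
$r+1$ of the remaining summands by the monomials $z_i^{2l-q}$. It is injective at
every point.

At least $(c-q)/2\geq rq/2$ summands of $\cW$ have degree at most $-q$. For large
$q$ we can choose among them $b+1$ disjoint groups of $r+1$ summands. Map each
group onto one summand of $\cV$ by suitable powers of $z_0,\dots,z_r$, and map the
unused summands to zero. This gives a surjection $g$.

We obtain a morphism $\PP^r\to\MM$. The bundle $\cW$ is unstable on every curve, so
$\PP^r\to M$ is finite by Lemma \ref{contracted}. All four bundles are split of
degree zero. Hence the family comes from a map
$\mathbb{A}^{r+1}\setminus\{0\}\to\hat H$ that is equivariant along a homomorphism
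$\mathbb{G}_m\to\tilde G$. As in the proof of Proposition \ref{curve}, every line
bundle on $\MM$ pulls back to the trivial bundle.
\end{proof}

\subsection{Families over non-projective threefolds}

\begin{prop}\label{small}
Let $B$ be a projective threefold whose singularities are ordinary double points,
and let $\pi:Y\to B$ be a small resolution, not necessarily projective. Suppose
that $Y$ has a line bundle $L$ of degree $1$ or $-1$ on each exceptional curve.
Then, for $(a,b,c,l)=(2,5,6,5)$, there is a morphism $Y\to\MM$ that is finite over
$M$.
\end{prop}

\begin{proof}
Define $\cA=L^{10}\oplus\OO\oplus L^{-10}$ and $\cW$ by \eqref{bundles}. Both are
unchanged when $L$ is replaced by $L^{-1}$. Fix an ample line bundle on $B$, and
write $\OO_Y(1)$ for its pullback.

\medskip
\noindent\emph{Step 1: a local model.}
On $\PP^1$, consider the section $(z_1^6,-z_0^4,0,\dots,0)$ of
$\bigoplus_{j=0}^6\OO(6-2j)$. It vanishes nowhere, and its cokernel is
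$$\OO(10)\oplus\OO(2)\oplus\OO\oplus\OO(-2)\oplus\OO(-4)\oplus\OO(-6).$$
This contains $\OO(10)\oplus\OO\oplus\OO(-10)$ as a subbundle, the last summand being
mapped to $\OO(-4)\oplus\OO(-6)$ by $(z_0^6,z_1^4)$.

Let $p$ be a node of $B$, let $C_p$ be its exceptional curve, and put
$\varepsilon=L\cdot C_p$. The conormal bundle of $C_p$ is $\OO(1)^{\oplus2}$. By the
theorem on formal functions, the sections of $L^\varepsilon|_{C_p}=\OO(1)$ extend to
$Y_p=\pi^{-1}(B_p)$, where $B_p$ is a small affine neighbourhood of $p$. After
shrinking $B_p$, they define a morphism $Y_p\to\PP^1$. We may also assume that $B_p$
contains no other node, and fix a trivialization of the ample line bundle on it.
Pulling back the model gives a nowhere vanishing section $s_p$ of $\cW$ on $Y_p$,
and a subbundle inclusion $f_p:\cA\to\cW/\OO s_p$.

\medskip
\noindent\emph{Step 2: the model survives perturbation.}
The module $H^1(Y_p,\cA^*)$ has finite length, so it is killed by $\mathfrak{m}_p^N$
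for some $N$. Let $s$ be a section of $\cW$ on $Y_p$ with
$$s-s_p\in\mathfrak{m}_p^{N+1}H^0(Y_p,\cW).$$
We claim that there is a map $f'_p:\cA\to\cW/\OO s$ that agrees with $f_p$ on $C_p$.

On an affine cover of $Y_p$, lift $f_p$ to maps $\varphi_i:\cA\to\cW$. Then
$\varphi_i-\varphi_j=s_p\otimes u_{ij}$, where $(u_{ij})$ is a cocycle with values in
$\cA^*$. Write
$$s-s_p=\sum_k\beta_k\beta'_k\psi_k,\qquad\beta_k\in\mathfrak{m}_p^N,\quad
\beta'_k\in\mathfrak{m}_p,\quad\psi_k\in H^0(Y_p,\cW).$$
By the choice of $N$, there are local sections $u_i^{(k)}$ of $\cA^*$ with
$\beta_ku_{ij}=u_i^{(k)}-u_j^{(k)}$. The maps
$$\varphi'_i=\varphi_i+\sum_k\beta'_k\,\psi_k\otimes u_i^{(k)}$$
satisfy $\varphi'_i-\varphi'_j=s\otimes u_{ij}$, and agree with the $\varphi_i$ on
$C_p$. This proves the claim.

\medskip
\noindent\emph{Step 3: globalization.}
Take $N$ large enough for all the nodes, and apply Serre's theorems to
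$\pi_*\cW$. For $\nu\gg0$, there are sections of $\cW(\nu)$ congruent to $s_p$ modulo
$\mathfrak{m}_p^{N+1}$ at every node. Moreover, the differences of such sections
generate $\cW(\nu)$ outside the exceptional curves. Since $\cW$ has rank $7>3$, a
general such section $s$ vanishes nowhere. Let $g:\cW\to\cV$ be the cokernel of
$s:\OO_Y(-\nu)\to\cW$. The bundle $\cV$ has rank $6$.

Apply the same argument to $\pi_*(\cA^*\otimes\cV)$ and to the maps $f'_p$ of Step
2. For $\nu'\gg0$, there are maps $f:\cA(-\nu')\to\cV$ that agree with $f'_p$ on each
$C_p$, and whose differences generate $(\cA^*\otimes\cV)(\nu')$ elsewhere. The
$6\times3$ matrices of rank less than $3$ have codimension $4>\dim Y$. So a general
such $f$ is injective at every point, and we obtain a morphism $Y\to\MM$.

Suppose that $Y\to M$ contracts an irreducible curve $\Gamma$. By Lemma
\ref{contracted}, $\cW$ is semistable on its normalization, so $L\cdot\Gamma=0$.
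Hence $\Gamma$ is not exceptional, and $\ker g=\OO_Y(-\nu)$ has negative degree on
it. Since $\cW$ has degree zero, this contradicts Lemma \ref{contracted}. So
$Y\to M$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complete} (ii)]
Recall Hironaka's construction \cite[Appendix B, Example 3.4.1]{Har}. Let
$C,C'\subset\PP^3$ be smooth curves meeting transversally at exactly two points
$p,p'$. Over $\PP^3\setminus\{p'\}$, blow up $C$ and then the strict transform of
$C'$. Over $\PP^3\setminus\{p\}$, use the opposite order. These two varieties glue to
a smooth complete threefold $Y$.

The ideal of $C\cup C'$ becomes invertible on $Y$. So $Y$ maps to the blow-up $B$
of $C\cup C'$, which is projective. Near $p$ and $p'$ this ideal is $(z,xy)$ in local
analytic coordinates. Hence $B$ has two ordinary double points, and $Y\to B$ is a
small resolution.

Let $\ell$ and $\ell'$ be the fibres of $Y\to\PP^3$ over general points of $C$ and
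$C'$. The two curves contracted by $Y\to B$ have numerical classes $\ell-\ell'$ and
$\ell'-\ell$, which is why $Y$ is not projective. The prime divisor of $Y$ lying
over $C$ has degree $-1$ on $\ell$ and $0$ on $\ell'$. It therefore has degrees $-1$
and $1$ on these two curves, and Proposition \ref{small} applies. The image of $Y$
in $M$ is complete. It is not projective, because $Y$ is finite over it.
\end{proof}

\end{document}
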